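\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\mw}{\overline{\operatorname{wt}}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\avg}{\operatorname{avg}}

\begin{document}
\title{Oscillation of asymptotic GIT compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every dimension $n\ge4$ we give a moduli space of canonically polarized manifolds whose Chow compactifications do not stabilize, even after the polarized varieties on the boundary are forgotten. For an explicit two-parameter family and large even $r$, the moduli map extends to the $r$-canonical Chow quotient if and only if the integer nearest to $\sqrt{r/12}$ is even. The proof rests on an exact determination of the Chow semistable limits of a family of surfaces whose KSBA limit is Chow unstable.
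\end{abstract}
\tableofcontents

\section{Introduction}

The ground field is $\mathbb C$. A canonically polarized manifold is Chow stable in its $r$-canonical embedding for $r\gg0$ (see \cite{Mum,G,Don}). So every irreducible component $M$ of the moduli space has a sequence of projective compactifications $\overline M_r$, its closures in the GIT quotients of the Chow varieties. For curves all but finitely many of these are $\overline M_g$. Koll\'ar asked whether the GIT compactification stabilizes in higher dimension too.

Wang and Xu \cite{WX} showed that the \emph{polarized varieties on the boundary} do not stabilize: an asymptotically Chow semistable limit must be the KSBA limit, and the latter can violate Mumford's bound on multiplicities. (See \cite{Ko} for a survey and \cite{MS} for recent work on this bound.) Their argument does not identify the Chow limits, and it does not compare the \emph{spaces} $\overline M_r$. The distinction matters. They point out that for their weighted pointed curves it is enough to correct the polarization by a fixed twist \cite{LW}, and Theorem \ref{t-sur} below gives surfaces with no asymptotically semistable limit whose moduli map is resolved by one blow-up, independent of $r$. In this note we answer the question for the spaces themselves.

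\begin{defn}
The compactifications $\overline M_r$ and $\overline M_{r'}$ are \emph{isomorphic} if there is an isomorphism between them commuting with the maps from $M$. The same definition applies to their normalizations.
\end{defn}

For even $r$, let $\sigma(r)$ be the integer nearest to $\sqrt{r/12}$.

\begin{thm}\label{t-main}
For every $n\ge4$ there is a component $M$ of the moduli space of canonically polarized $n$-dimensional manifolds with the following property. If $r,r'$ are large even integers and $\sigma(r)\not\equiv\sigma(r')\pmod 2$, then $\overline M_r$ and $\overline M_{r'}$ are not isomorphic, and neither are their normalizations.
\end{thm}

On any arithmetic progression of even integers, $\sigma$ takes all large values. Thus $\overline M_r$ does not become constant for sufficiently divisible $r$, and it is not eventually periodic.

The examples are quotients of products of curves. Let $C_t$ be a family of \'etale $\bmu_4$-covers of curves of large genus, degenerating to an irreducible curve $C_0$ with one node. Let $D_u$ be a similar family of \'etale double covers, and $E$ the normalization of $D_0$ (see Subsection \ref{ss-curves}). Let $\zeta\in\bmu_4$ act on $D_u$ and $E$ through $\zeta^2$, and put
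$$S_{t_1,t_2}=(C_{t_1}\times C_{t_2})/\pm1,\qquad X_{t,u}=(C_t\times C_t\times D_u\times E)/\bmu_4 .$$
These are smooth and canonically polarized when both parameters are nonzero. Theorem \ref{t-main} comes from the second of the following two results.

\begin{thm}\label{t-sur}
Let $r$ be large and even, and $s=2\sigma(r)$.
\begin{enumerate}
\item[(1)] The $r$-canonical Chow semistable limit of $S_{t,t}$ is given by a surface with two components which does not depend on $r$. One component is a blow-up of $S_{0,0}$. The other is $\PP^1\times\PP^1$, polarized by $\sO(s,s)$.
\item[(2)] The map from the $(t_1,t_2)$-plane to the Chow quotient is not regular at the origin. It is regular on the blow-up of the origin.
\end{enumerate}
\end{thm}

\begin{thm}\label{t-four}
Let $r$ be large and even. The map from the $(t,u)$-plane to the $r$-canonical Chow quotient defined by $X_{t,u}$ is regular at the origin if and only if $\sigma(r)$ is even.
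\end{thm}

Our strategy is the following. By \cite{WX}, a Chow semistable filling minimizes the GIT height. Blowing up the worst point of $S_{0,0}$ with multiplicity $s$ lowers the normalized height by about $s-s^3/r$, which suggests $s\approx\sqrt{r/3}$. We have to show that no other modification does better, and we must do so exactly, because the fourfolds detect $s$ modulo $4$. We cut each curve into two toric legs at the node and a remainder. Harder--Narasimhan filtrations show that the remainder is stable with a margin of order $1/r$. Averaging over the position of the cut makes the cutting error smaller than this margin. What is left is an inequality for convex functions on lattice polygons, which we prove by triangulation.

The use of Harder--Narasimhan filtrations together with Clifford's theorem follows Xiao \cite{X}. The link between Chow weights and triangulations is due to Kapranov, Sturmfels and Zelevinsky \cite{KSZ}, and counting simplices at each vertex was used to prove Chow stability of toric varieties in \cite{LLSW,Lee}. We do not decide whether Theorem \ref{t-main} holds for $n=2,3$, nor whether one $M$ can have infinitely many pairwise non-isomorphic compactifications $\overline M_r$.

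\medskip
\noindent{\bf Notations and Conventions.}
Parameter spaces are germs at the origin. We fix a sufficiently large genus $h$, and then take $r$ even and sufficiently large. Put
$$\delta=h^{-1/2},\qquad \beta=\Bigl(1-\frac1{2r}\Bigr)^{-1},\qquad \epsilon=\beta^2-1,\qquad s=2\sigma(r).$$
The letter $c$ denotes a constant in $(0,1/4]$ which may be decreased finitely many times. Both $c$ and the constants in $O(\cdot)$ are independent of $h$ and $r$. So $c/r$ absorbs $O(\delta/r)$ and $O(r^{-2})$. Let $\cR$ be the set of multiples of $4$ in $[r/\delta,2r/\delta]$.

Since $3(s-1)^2<r<3(s+1)^2$ and $r-\frac34<\epsilon^{-1}<r-\frac12$, we have
\begin{equation}\label{e-s}
\epsilon(s-1)^2+\frac{\epsilon}{12}\ \le\ \frac13\ \le\ \epsilon(s+1)^2-\frac{\epsilon}{12}.
\end{equation}

\section{Chow weights}

In this section we recall the numerical criterion for Chow stability and prove the estimate for the remainder.

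\subsection{Weights on section rings}

A \emph{weight} on a finite dimensional vector space $U$ is a function $\lambda:U\to\mathbb R\cup\{-\infty\}$, finite away from $0$, whose sublevel sets are subspaces. Write $\wt(U)$ and $\mw(U)$ for the sum and the mean of its values on an adapted basis, and $\min\lambda$ for its least finite value. A subquotient inherits a weight by minimizing over representatives, and $\wt$ is additive in exact sequences.

A weight on a graded ring $A=\bigoplus A_k$ is a weight on each $A_k$, bounded linearly in $k$, with $\lambda(ab)\le\lambda(a)+\lambda(b)$. If $\dim A_k\sim\vol(A)k^n$, put
$$e(A)=\lim \wt(A_k)/k^{n+1},\qquad \bar e(A)=e(A)/\vol(A).$$
We may \emph{shift} $\lambda$ by adding a constant times the degree. We use three standard facts.

\medskip\noindent
{\bf (a) The numerical criterion.} Let $A$ be the section ring of a reduced equidimensional polarized scheme $(X,L)$, and $V\subset A_1$ a base point free subspace. A basis $v_i$ of $V$ and integers $\lambda_i\ge0$ define an ideal $\mathcal I=(\tau^{\lambda_i}v_i)$ on $X\times\mathbb A^1_\tau$. They also define a weight on $A$: for $a\in A_k$, $\lambda(a)$ is the least $j$ such that $\tau^ja$ is a section of $\mathcal I^kL^k$. Note that $\lambda(v_i)\le\lambda_i$. By \cite[Theorem 2.9]{Mum}, the push-forward of $X$ to $\PP(V)$ is Chow semistable if
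$$\bar e(A)\le\mw(V)$$
for all these weights. If a finite group acts on $(X,L,V)$, it suffices by \cite{Ke} to test invariant weights.

Fix a component of $X$, and shift $\lambda$ so that $0$ is the least weight of an element of $V$ not vanishing on it. Localizing $\mathcal I$ at the generic point shows that every homogeneous element not vanishing on this component then has weight $\ge0$.

\medskip\noindent
{\bf (b) The convex transform.} Let $X$ be integral and $\nu$ the valuation of a flag at a smooth point. For a weight on $A$, let $\Phi$ be the largest lower semicontinuous convex function on the Okounkov body with $\Phi(\nu(a)/k)\le\lambda(a)/k$ for all $0\ne a\in A_k$. Then $e(A)=\int\Phi$ by \cite[Theorem 1.11]{BC}.

\medskip\noindent
{\bf (c) Toric directions.} Let $X$ be integral and $Q$ a lattice polytope. Consider a weight on $\bigoplus_k\bigoplus_{\alpha\in kQ}H^0(X,L^k)z^\alpha$ which is a direct sum over the lattice points $\alpha$. Integrating its convex transform over the Okounkov body of $X$ gives a convex function $f$ on $Q$. The subring over a subpolytope $Q'$ has $e=\int_{Q'}f$. At a lattice point $\alpha\in Q$ we have $f(\alpha)\le e(\alpha)$, where $e(\alpha)$ denotes the value of $e$ on the ring $\bigoplus_kH^0(X,L^k)z^{k\alpha}$.

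\medskip
Finally, a convex function $\Phi$ on an $n$-dimensional convex body satisfies
\begin{equation}\label{e-conv}
\avg\Phi-\inf\Phi\le2(2^n+1)\avg|\Phi-\tau|\qquad\text{for all }\tau\in\mathbb R .
\end{equation}
To see this, average $\Phi(\frac{x+x_0}2)\le\frac12(\Phi(x)+\Phi(x_0))$ over $x$. The mean of the left side is at least $\tau-2^n\avg|\Phi-\tau|$.

\subsection{The curves}\label{ss-curves}

For $m=2,4$, take a $\bmu_m$-cover of a curve of genus $h$ which is totally ramified at two points $p_+,p_-$ and \'etale elsewhere. The tangent characters at $p_\pm$ are inverse to each other. Gluing $p_+$ to $p_-$ gives an admissible cover \cite{HM}. It has an equivariant smoothing with local equation $xy=t$ and action $(x,y)\mapsto(\zeta x,\zeta^{-1}y)$, and the action on the smooth fibers is free. This defines $C_t$ for $m=4$ and $D_u$ for $m=2$. The normalization $E$ of $D_0$ has an involution fixing exactly $p_\pm$.

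We call $C_t$, $D_u$ and $E$, with their groups, \emph{model curves}. This includes $t=0$ and $u=0$. Model curves and their products are polarized by $L=\omega^{\otimes r}$. On each curve $d=\deg L\ge 3hr$, and the group acts trivially on the fibers of $L$ at fixed points. A product $X$ of $n$ model curves is integral and projectively normal, and
$$\vol(X)=\beta^n\,h^0(X,L).$$
\emph{From now on all weights are invariant under the product of the groups of the factors.}

\subsection{Slicing along a curve}

We say that a product $X$ of model curves \emph{has a margin} if every weight on its section ring satisfies
\begin{equation}\label{e-margin}
\bar e\le\mw(U)-\frac cr\bigl(\mw(U)-\min\lambda|_U\bigr),\qquad U=H^0(X,L).
\end{equation}
A point has a margin.

Let $X$ be a product of $n-1\le3$ model curves. Let $C$ be another model curve, $\tilde C$ its normalization, and $G$ a subgroup of order $m$ of its group. We let $G$ act on $X$ through the groups of the factors. Either put $P=p_++p_-$ (if $C$ is $C_0$, $D_0$ or $E$), or assume that $C$ is smooth and $G$ acts freely on it and put $P=0$. Let $A^j$ be the section ring of $L(-jP)\boxtimes L$ on $\tilde C\times X$, and fix $R\in\cR$.

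\begin{lem}\label{l-slice}
Assume that $X$ has a margin. Let $V\subset A^{R-4}_1$ be an eigenspace of $G$, and $\lambda$ a weight on $A^{R-4}$ which is nonnegative on $V\setminus0$.
\begin{enumerate}
\item[(1)] $e(A^R)\le m\beta^n(1+O(\delta/r))\wt(V)$.
\item[(2)] Suppose there is $0\ne a_0\in A^0_1$ such that $\lambda(a_0^{k-1}a)\le\lambda(a)$ whenever $a\in V$ and $a_0^{k-1}a\in A^R$. Then $e(A^R)\le m\beta^n(1-c/r)\wt(V)$.
\end{enumerate}
\end{lem}

In practice $\lambda$ comes from a larger ring, in which $a_0$ has weight $0$.

\begin{proof}
Let $g$ be the genus of $\tilde C/G$ and $\bar d=\deg L(-RP)/m$. By Riemann--Hurwitz $mg=d/2r+O(1)$, so $g/\bar d=(1+O(\delta))/2r$. Put
$$\gamma=\frac{\wt(V)}{(\bar d-g)\dim U}.$$
Then $\vol(A^R)\gamma=m\beta^n(1+O(\delta/r))\wt(V)$, and we have to compare $\bar e=\bar e(A^R)$ with $\gamma$.

\smallskip
\emph{Step 1: the slices.} Write $U=\bigoplus U_\chi$ as a sum of eigenspaces of $G$. The space $V$ and its weight split accordingly. Put $N_i=L(-RP+i(p_+-p_-))$. The group $G$ acts by the same character on the fibers of $N_i$ at $p_+$ and $p_-$, and this character runs over all characters as $i$ runs modulo $m$. So for each $\chi$ we can choose $-4<i\le0\le i'<4$ with the following property. The sections of $N_i\otimes U_\chi$ lying in $V$ are the sections of $\bar N_i\otimes U_\chi$ on $\tilde C/G$, where $\bar N_i$ has degree $\bar d$ and pulls back to $N_i$; and likewise for $i'$. If $P=0$, take $i=i'=0$. Choose $\theta\in[0,1]$ with $\theta i+(1-\theta)i'=0$.

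Let $\sE_{i,\tau}\subset\bar N_i\otimes U_\chi$ be the subsheaf generated by the sections of weight $\le\tau$. Its Harder--Narasimhan slopes lie in $[0,\bar d]$. Let $\sE_{i,\tau}^{\ge\mu}$ be the part with slopes $\ge\mu$. Only finitely many sheaves occur, so we can fix $q\in\tilde C\setminus P$ at which they all pull back to subbundles. For $0\le\mu\le\bar d$, the fibers of $\sE^{\ge\mu}_{i,\tau}$ at $q$ are the sublevel sets of a nonnegative weight $\lambda_{i,\mu}$ on $U_\chi$. It is nondecreasing in $\mu$.

Define a measure $\kappa$ on $[0,\bar d]$ by $\kappa([0,\mu])=\max(1+\mu/2,\,1+\mu-g)$. A semistable bundle of slope $\mu\ge0$ has $h^0\le\mathrm{rank}\cdot\kappa([0,\mu])$, by Riemann--Roch and Clifford's theorem \cite[Theorem 2.1]{BGN}. Hence
$$h^0(\sE_{i,\tau})\le\int\mathrm{rank}\,\sE_{i,\tau}^{\ge\mu}\,d\kappa(\mu),$$
with equality for $\tau\gg0$. Taking codimensions and integrating over $\tau\ge0$ gives
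$$\int\wt(U_\chi,\lambda_{i,\mu})\,d\kappa\le\wt H^0(\bar N_i\otimes U_\chi).$$
Choose a basis of $U_\chi$ adapted to both $\lambda_{i,\mu}$ and $\lambda_{i',\mu}$, consisting of eigenvectors for the groups of the factors of $X$. Let $\lambda_\mu$ be the weight on $U$ which is diagonal in these bases, with values $\theta\lambda_{i,\mu}+(1-\theta)\lambda_{i',\mu}$. Its mean $F(\mu)$ is nonnegative and nondecreasing. As $\lambda\ge0$ on $V\setminus 0$, summing over $\chi$ gives
\begin{equation}\label{e-kappa}
\int F\,d\kappa\le(\bar d-g)\gamma .
\end{equation}

\smallskip
\emph{Step 2: comparison of convex transforms.} Use the flag consisting of $\{q\}\times X$ followed by a flag on $X$. The Okounkov body of $A^R$ is the product of $[0,m\bar d]$ and the body of $X$. Let $\Phi$ be the transform of $\lambda|_{A^R}$, and $\Phi_\mu$ the transform of the weight generated by $\lambda_\mu$ on the section ring of $X$. We claim that
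\begin{equation}\label{e-Phi}
\Phi(m\mu,\cdot)\le\Phi_\mu\qquad(0<\mu\le\bar d).
\end{equation}

Take a monomial $\prod v^{k_v}$ of degree $k$ in the above basis. Write $k_v=l_v+l'_v$ with $l_v=\lfloor\theta k_v\rfloor$, where $i,i',\theta$ are those attached to the character of $v$. In this step ``bounded'' means independently of $k$ and of the monomial. Since we are in characteristic zero, the pull-back to $\tilde C$ of
$$\bigotimes_v \mathrm{Sym}^{l_v}\sE^{\ge\mu}_{i,\lambda_{i,\mu}(v)}\otimes\mathrm{Sym}^{l'_v}\sE^{\ge\mu}_{i',\lambda_{i',\mu}(v)}$$
has minimal slope $\ge km\mu$. It maps to $N_0^k(b(p_+-p_-))\otimes H^0(X,L^k)$ with $b$ bounded. It is still globally generated after twisting by $-|b|P-jq$, where $j$ is $\lfloor km\mu\rfloor$ minus a suitable constant. We obtain an element of $A^R_k$ which vanishes to order $j$ along $\{q\}\times X$ and has leading coefficient $\prod v^{k_v}$.

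The sheaves $\sE_{i,\tau}$ are generated by sections of weight $\le\tau$. So the global sections on $\tilde C$ of all products of their symmetric powers form a finite multigraded module over the polynomial ring on these sections. Our element therefore has weight at most $\sum k_v\lambda_\mu(v)$ plus a bounded term.

By linearity, every $a\in H^0(X,L^k)$ with $k\gg0$ is the leading coefficient of an element of order $j$ and weight at most $\lambda_\mu(a)$ plus a bounded term. Applying this to high powers of a given section proves \eqref{e-Phi}.

\smallskip
\emph{Step 3: conclusion.} Put $\tau=F(2g)$, and let $\bar F$ be the mean of $F$ on $[0,\bar d]$. The density of $\kappa$ is $\frac12$ on $(0,2g)$ and $1$ beyond $2g$. So \eqref{e-kappa} gives $(\bar d-g)\gamma\ge\bar d\bar F-g\tau$. By monotonicity, $\tau\le2\bar F$ and $\avg|F-\tau|\le\bar F-\tau+4g\tau/\bar d$. Thus
$$\gamma-\bar F\ge\frac1{4r}\avg|F-\tau|-O(r^{-2})\gamma .$$
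Put $H(\mu)=F(\mu)-\min\lambda_\mu$. By \eqref{e-margin} and \eqref{e-Phi},
$$\bar F-\bar e\ge\avg|\Phi_\mu-\Phi(m\mu,\cdot)|+\frac cr\avg H.$$
The function $\Phi_\mu$ is at least $\min\lambda_\mu$ and has mean at most $F(\mu)$, so $\avg|\Phi_\mu-F(\mu)|\le2H(\mu)$ for each $\mu$. Adding these inequalities and using \eqref{e-conv}, we get
$$\gamma-\bar e\ge\frac cr(\bar e-\inf\Phi)-O(r^{-2})\gamma .$$
This proves (1). It also proves (2) once we know that $\inf\Phi\le\gamma/4$.

The elements of $V$ vanishing to order $\ge d/4$ along $P$ form a subspace of dimension at least $\frac13(\bar d-g)\dim U$. It contains some $a\ne0$ with $\lambda(a)\le3\gamma$. As $d/4\ge12R$, we have $a_0^{11}a\in A^R_{12}$. Hence $\inf\Phi\le\gamma/4$.
\end{proof}

\begin{lem}\label{l-prod}
Every product of at most three model curves has a margin.
\end{lem}

\begin{proof}
We pass from $X$ to $C\times X$, of dimension $n$. Let $V=H^0(C\times X,L)$, shift so that $\min\lambda|_V=0$, and take $G$ trivial. If $C$ is smooth, apply Lemma \ref{l-slice}(2) with $P=0$.

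If $C$ is nodal, expand sections in the monomials $z^j$, where $z^j=x^j$ for $j\ge0$ and $z^j=y^{-j}$ for $j\le0$. Order the exponents lexicographically by $(|j|,j)$, and let $V_j$ be the corresponding graded pieces of $V$. The pieces with $|j|<kR$ in degree $k$ form two rings as in (c), over $[-R,0]$ and $[0,R]$. By the trapezoid rule, the margin of $X$, and Lemma \ref{l-slice}(2),
$$e\le\beta^{n-1}\sum_{|j|\le R}\wt(V_j)+\beta^n\Bigl(1-\frac cr\Bigr)\sum_{|j|\ge R-4}\wt(V_j).$$
A given $j$ occurs in both sums for a proportion $O(\delta/r)$ of the values $R\in\cR$. Averaging over $R$ gives $e\le\beta^n(1-c/r)\wt(V)$, with a smaller $c$.
\end{proof}

\section{Reduction to lattice polygons}

In this section we construct the limit surface, reduce its Chow weights to integrals of piecewise convex functions in the plane, and estimate these integrals.

\subsection{The limit surface}\label{ss-Y}

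Consider the family $C_{t^2}\times C_{wt^2}$, with $t$ near $0$ and $w\in\mathbb C$. Near the product of the two nodes it is given by
$$x_1y_1=t^2,\qquad x_2y_2=wt^2 .$$
Blow up $\fm=(t,x_1,y_1,x_2,y_2)$, let $B$ be the exceptional divisor, and use the polarization $\mathcal L=L(-sB)$. Let $Y=Y_w$ be the fiber over $(0,w)$. It is the union of the strict transform of $C_0\times C_0$, which we call the \emph{main component}, and the quartic surface in $\PP^4$ defined by the two equations above.

For $\alpha\in\ZZ^2$ put $|\alpha|=|\alpha_1|+|\alpha_2|$ and $z^\alpha=z_1^{\alpha_1}z_2^{\alpha_2}$, with the convention of Lemma \ref{l-prod}. The monomials
\begin{equation}\label{e-mon}
t^{\max(ks-|\alpha|,0)}z^\alpha,\qquad\alpha\in\ZZ^2,
\end{equation}
form a topological basis of the completion of $\fm^{ks}$ over the base. In particular the blown-up family is flat. The direct image of $\mathcal L^k$ is the kernel of the surjection from the direct image of $L^k$ to $L^k/\fm^{ks}L^k$, and it is free. Its fiber at $(0,w)$ has a subspace spanned by the monomials with $|\alpha|<ks$. The quotient by this subspace is $H^0(C_0\times C_0,\fm^{ks}L^k)$. We take the sum of these fibers as the section ring of $Y$; it agrees with the usual one in large degrees.

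A section of degree $k$ on $Y$ is determined by its coefficients with respect to \eqref{e-mon}. Call $\{|\alpha|\le s\}$ the \emph{diamond}, and divide the plane into six closed \emph{cells}: the two halves $\pm\alpha_2\ge0$ of the diamond, and the parts $|\alpha|\ge s$ of the four quadrants. In degree $k$ we dilate this picture by $k$. On $Y$, the product of the monomials with exponents $\alpha$ and $\alpha'$ is a multiple of the monomial with exponent $\alpha+\alpha'$. The multiple is nonzero if the two lie in a common cell. It is zero unless they lie in a common cell or both lie in the diamond.

Order the exponents in degree $k$ lexicographically by
$$\Psi(\alpha)=\bigl(\max(|\alpha_1|,\,ks-|\alpha_2|),\ \alpha_1,\ |\alpha_2|,\ \alpha_2\bigr).$$
The \emph{label} of a section is its least exponent with nonzero coefficient. The function $\Psi$ is additive on each cell and superadditive on the diamond. So if two labels lie in a common cell, they add under multiplication and the leading coefficients multiply.

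We use the same language for the surface $D_0\times E$, which is its own main component. Here we expand at the two points $(\text{node},p_\pm)$. The exponents lie in two copies of the half-plane $\alpha_2\ge0$, indexed by the sign $\pm$. The cells are the four quadrants, and $\Psi=(|\alpha_1|,\alpha_1,\alpha_2,\pm k)$.

\subsection{Cutting out a window}

Let $T$ be $Y$ or $D_0\times E$, and $Z$ a product of $l\le2$ model curves. Let $G$ be a group of order $m$ acting through the groups of the factors, faithfully on each of the two curves defining $T$. Let $A$ be the section ring of $T\times Z$, $V\subset A_1$ an eigenspace of $G$, and $\lambda$ a weight on $A$. We shift $\lambda$ so that $0$ is the least weight of an element of $V$ not vanishing on the main component.

Labels are defined on $A$, with coefficients in $H^0(Z,L^k)$. Let $V_\alpha$ be the graded piece of $V$ with label $\alpha$. Then $\wt(V)=\sum\wt(V_\alpha)$. We have $\wt(V_\alpha)\ge0$ unless $T=Y$ and $|\alpha|<s$.

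In the range $|\alpha_1|,|\alpha_2|\le k(\max\cR+4)$, every element of $H^0(Z,L^k)$ occurs as a leading coefficient, by Riemann--Roch on the two curves. Hence (c) gives a function $f$ on this range, convex on each cell, with $f(\alpha)\le e(\alpha)$. For $R,R'\in\cR$ let
$$\Omega_j=\{|\alpha_1|\le R+j,\ |\alpha_2|\le R'+j\}.$$

\begin{prop}\label{p-cut}
Let $I$ be a set of labels with $|\alpha|\le s$, containing the diamond if $T=Y$. Suppose that, for some real number $K$ and all $R,R'\in\cR$,
$$\int_{\Omega_0}f\le m\beta^l\Bigl(K+(1+O(r^{-2}))\sum_{\alpha\in\Omega_4\setminus I}\wt(V_\alpha)\Bigr).$$
Then
$$e(A)\le m\beta^l\Bigl(K+\beta^2\bigl(1-\frac cr\bigr)\sum_{\alpha\notin I}\wt(V_\alpha)\Bigr).$$
\end{prop}

\begin{proof}
Divide the labels in degree $k$ into three sets. Those with $|\alpha_1|<kR$ and $|\alpha_2|<kR'$ contribute $\int_{\Omega_0}f$ to $e(A)$.

Those with $|\alpha_1|\ge kR$ form the subring $A^R$ of Lemma \ref{l-slice}, where $C$ is the first curve and $X$ is the product of the second curve and $Z$. By Lemma \ref{l-prod}, $X$ has a margin, and our normalization supplies $a_0$. So this set contributes at most
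$$m\beta^{l+2}(1-c/r)\sum_{|\alpha_1|\ge R-4}\wt(V_\alpha).$$

The remaining labels form rows $\alpha_1=j$, $|\alpha_2|\ge kR'$, with $|j|<kR$. Each row is an interval for our order, and its subquotient is the space of sections of $L^k(-kR'P)\boxtimes L^k$ on the product of the normalized second curve and $Z$. By the superadditivity of $\Psi$, the rows with $j\ge0$ form a weighted ring as in (c), and so do those with $j\le0$. The same holds with $R'-4$ in place of $R'$. Use the trapezoid rule in $j$, and apply Lemma \ref{l-slice}(1), with $X=Z$, to the ring over each integer $j$. The rows contribute at most
$$m\beta^{l+1}(1+O(\delta/r))\sum_{|\alpha_1|\le R,\ |\alpha_2|\ge R'-4}\wt(V_\alpha).$$

In each of the three bounds, a label outside $I$ has coefficient at most $m\beta^{l+2}(1-c/r)$. It occurs more than once only if $|\alpha_1|$ is within $4$ of $R$ or $|\alpha_2|$ is within $4$ of $R'$. This happens for a proportion $O(\delta/r)$ of the pairs $(R,R')$. Averaging over all pairs completes the proof.
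\end{proof}

\subsection{Two triangulations}

Let $\Lambda=\{\alpha\in\ZZ^2:\alpha_1+\alpha_2\text{ is even}\}$. The diamond contains $(s+1)^2$ points of $\Lambda$, of which $(s-1)^2$ are interior.

\begin{lem}\label{l-tri}
Let $\rho\ge0$ be a function on $\Lambda$, supported in the diamond, with $\rho(-\alpha)=\rho(\alpha)$ and $\sum\rho=\frac13$. Let $f$ be convex on each of the six cells. Let $\phi$ be a function on $\Lambda$ which dominates $f$ on every cell and is nonnegative outside the diamond. Then
$$\int_{\Omega_0}f\le2\sum_{\alpha\in\Lambda\cap\Omega_2}(1+\rho(\alpha))\phi(\alpha).$$
\end{lem}

\begin{proof}
By taking convex combinations we may assume that $\rho$ has mass $\frac16$ at each of $a$ and $-a$, where $a_2\ge0$ and $|a|\le s$. (The masses add if $a=0$.)

The plane is tiled by the squares with vertices $b\pm(1,0)$, $b\pm(0,1)$, for $b\in\ZZ^2\setminus\Lambda$. Let $N=\{b:b_2-a_2>|b_1-a_1|\}$. Cut the square centered at $b$ along its vertical diagonal if $b\in N\cup(-N)$, and along its horizontal diagonal otherwise. The cones $\pm N$ miss the horizontal axis and contain the points $(0,b_2)$ with $|b_2|>s$. So every cell is a union of triangles.

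Let $\psi$ be the indicator function of $N\cup(-N)$. The number of triangles at $\alpha\in\Lambda$ is
$$6+\psi(\alpha+(0,1))+\psi(\alpha-(0,1))-\psi(\alpha+(1,0))-\psi(\alpha-(1,0)).$$
In the coordinates $b_2\pm b_1$, the indicator function of each cone is a product of two step functions, and the last four terms are the mixed difference. The number is therefore $6+6\rho(\alpha)$.

Each triangle has area $1$, so the piecewise linear hat function at $\alpha$ has integral $2(1+\rho(\alpha))$. Now bound $f$ by the piecewise linear interpolation of $\phi$. Hat functions whose support leaves $\Omega_0$ have nonnegative coefficients, so we may integrate them over their whole support.
\end{proof}

Now let $Z=D_u\times E$ and $v=\vol(Z)\ge h^2r^2$. Let $W_\pm\subset H^0(Z,L)$ be the eigenspaces of the diagonal involution. Both have dimension $v/2\beta^2$, because the action is free for $u\ne0$ and the dimensions do not depend on $u$. Given a weight on the section ring of $D_0\times E$, let $\ell$ be the mean, over the two fixed points $p$, of
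$$\ell_p=\inf\{\lambda(a)/k:\ k\ge1,\ a\in H^0(Z,L^k),\ a(p)\ne0\}.$$

\begin{lem}\label{l-Z}
If $u\neq0$, every weight on the section ring of $Z$ satisfies $\bar e\le\mw(W_\pm)$. If $u=0$, it satisfies
\begin{align}
\bar e&\le\mw(W_-)+\frac2{3v}\bigl(\ell-\mw(W_-)\bigr),\label{e-odd}\\
\bar e&\le\mw(W_+)-\frac\theta{3v}\bigl(\ell-\mw(W_+)\bigr)\qquad\text{for }0\le\theta\le4\beta^3.\label{e-even}
\end{align}
\end{lem}

\begin{proof}
The statements are invariant under shifts, so assume that the least weight on the eigenspace in question is $0$. For $u\ne0$ apply Lemma \ref{l-slice}(2) with $C=D_u$. For $u=0$ we use Proposition \ref{p-cut} with $T=D_0\times E$, $l=0$ and $m=2$.

The labels of $W_+$ and $W_-$ are the points $(j,i)$ with $j+i$ even and odd respectively. In both cases, triangulate each half-plane by those triangles
$$(j,i),\,(j,i+2),\,(j\pm1,i+1)\qquad\text{and}\qquad(j-1,0),\,(j+1,0),\,(j,1)$$
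whose vertices are labels. They have area $1$. A vertex $(j,i)$ lies on $4$, $5$ or $6$ of them according as $i=0$, $i=1$ or $i\ge2$.

For $W_+$ the cells are unions of triangles. Let $I$ consist of the two origins, and let $b$ be the sum of the weights of the two corresponding graded pieces. Then $b\ge0$ and $b\ge2\ell$. Interpolating as in Lemma \ref{l-tri}, we can take $K=\frac23b$. Since $\beta^2(1-c/r)-\frac23\ge\beta^3/3\ge\theta/12$, we obtain
$$e\le v(1-c/r)\mw(W_+)-\frac\theta6b\le v(1-c/r)\mw(W_+)-\frac\theta3\ell .$$

For $W_-$, only the triangle $(-1,0),(1,0),(0,1)$ is not contained in a cell. Bisect it by adding the vertex $(0,0)$. The new hat function has integral $\frac13$, and the other hat functions do not increase. In both cells at $p$ we have $f(0,0)\le\ell_p$. Indeed, multiplying a section with label in such a cell by high powers of a section not vanishing at $p$ does not change the label. So we can take $I=\emptyset$ and $K=\frac13\ell$, and we obtain
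$$e\le v(1-c/r)\mw(W_-)+\frac23\ell .$$
Since $\mw(W_\pm)\ge0$ and $c/r\ge2/3v$, both inequalities follow.
\end{proof}

\section{Examples}

We use the following remark. Suppose that a regular family of vectors over a smooth surface germ consists of semistable Chow forms away from the origin. Then \emph{the map to the Chow quotient is regular at the origin if and only if the vector at the origin is nonzero and semistable.} Indeed, the map is given by invariants of a common degree. They have no common factor, and the local ring is factorial. Note also that regularity of a map from a normal variety can be checked after a finite surjective base change by a normal variety.

\subsection{Surfaces}

\begin{proof}[Proof of Theorem \ref{t-sur}]
Let $V$ be the space of $\pm1$-invariant sections of degree one on $Y_w$. Its labels lie in $\Lambda$. It has no base points off $B$, by Riemann--Roch on the two curves. It has none on $B$, because the vertices of the diamond lie in $\Lambda$. We show that it defines a Chow semistable cycle. Let $\lambda$ be a weight as in (a), normalized on the main component.

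By \eqref{e-s} there is a function $\rho$ as in Lemma \ref{l-tri} which equals $\epsilon$ in the interior of the diamond and equals a constant in $[0,\epsilon]$ on its boundary. Apply Lemma \ref{l-tri} with $\phi(\alpha)=\wt(V_\alpha)$. These numbers are nonnegative on the boundary of the diamond. So Proposition \ref{p-cut} applies with $l=0$, $m=2$, $I$ the diamond, and $K=\beta^2\sum_I\wt(V_\alpha)$. It gives $e\le2\beta^2\wt(V)$. We have $\vol(Y)=2\beta^2\dim V$, as on the general fiber, so this says $\bar e\le\mw(V)$.

Thus $Y_w/\pm1$ gives a semistable cycle for every $w$. For $w=1$, the quotient of the exceptional component is the toric surface of the diamond with respect to $\Lambda$, which is $(\PP^1\times\PP^1,\sO(s,s))$. This proves (1). The $(t,w)$-plane is a double cover of one chart of the blow-up of the origin, and the other chart is symmetric. So the map is regular on the blow-up.

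Finally, $S_{t_1,t_2}$ is semistable for $(t_1,t_2)\ne(0,0)$, by Lemma \ref{l-slice}(2) applied to a smooth factor. The surface $S_{0,0}$ has a point where four quadric cones meet. Its multiplicity is $8$, whereas semistability would force multiplicity at most $6\beta^2$ by \cite[Proposition 3.1]{Mum}. So the map is not regular at the origin.
\end{proof}

\begin{rem}
Passing from the KSBA family $S_{t^2,t^2}$ to the semistable one lowers the degree of the direct image by $\sum_\Lambda\max(s-|\alpha|,0)=(s^3-s)/3$, and the top self-intersection of the polarization by $2s^3$. So the geometric height of \cite{WX}, divided by the degree of a fiber, drops by
$$s-(1-\beta^{-2})s^3\ \sim\ \tfrac23\sqrt{r/3}.$$
A fixed model with polarization $rK$ plus a fixed vertical divisor would give a rational function of $r$. Hence the correction which works for weighted pointed curves cannot work for surfaces.
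\end{rem}

\subsection{Fourfolds}

\begin{proof}[Proof of Theorem \ref{t-four}]
Replace $t$ by $t^2$. Take the family of Subsection \ref{ss-Y} with $w=1$, multiply it by $Z=D_u\times E$, and let $V$ be the bundle of $\bmu_4$-invariant sections of degree one. For $t\neq0$ this is the $r$-canonical system of $X_{t^2,u}$.

The Chow form of the full system of sections of degree one is a polynomial in five sections, regular in $(t,u)$. It vanishes exactly when they have a common zero. Let $\mathrm{Ch}(t,u)$ be its restriction to $V$. This is the Chow form of the push-forward cycle if $V$ is base point free, and it is zero otherwise.

For $t=0$, the piece $V_\alpha$ is zero unless $\alpha\in\Lambda$, for $\alpha$ in any window. Call $\alpha\in\Lambda$ \emph{even} or \emph{odd} according to the parity of $(\alpha_1+\alpha_2)/2$. Then $V_\alpha=W_+$ for even $\alpha$ and $V_\alpha=W_-$ for odd $\alpha$. There are no base points off $B\times Z$, since there $\bmu_4$ acts freely on one of the first two coordinates. The system $W_+$ is base point free, and so is $W_-$ if $u\ne0$. If $u=0$, then $W_-$ vanishes at the fixed points. The four vertices of the diamond have the parity of $\sigma(r)$, and at a torus fixed point of $B$ only the corresponding vertex monomial is nonzero. Therefore $V$ has base points exactly when $t=u=0$ and $\sigma(r)$ is odd. In that case $\mathrm{Ch}(0,0)=0$.

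By the remark at the start of this section, it remains to show that $\mathrm{Ch}(t,u)$ is semistable in all other cases. For a weight as in (a), the required inequality is
\begin{equation}\label{e-goal}
e\le4\beta^4\wt(V).
\end{equation}

\smallskip
\emph{Case 1: $t\ne0$.} This is Lemma \ref{l-slice}(2) with $C=C_{t^2}$, $G=\bmu_4$ and $P=0$.

\smallskip
For $t=0$ we normalize on the main component and use Proposition \ref{p-cut} with $l=2$, $m=4$ and $I$ the diamond. Over each $\alpha$ we have a weight on the section ring of $Z$, with invariants $\bar e(\alpha)=e(\alpha)/v$ and, if $u=0$, $\ell(\alpha)$. By (a), $e(\alpha)\ge0$ for $|\alpha|\ge s$. So for any $\rho$ as in Lemma \ref{l-tri},
\begin{equation}\label{e-win}
\int_{\Omega_0}f\le2v\sum(1+\rho(\alpha))\,\bar e(\alpha),
\end{equation}
where we may let the sum run over the odd points of $\Omega_2$ and the even points of $\Omega_4$. Note that $2v\,\mw(V_\alpha)=4\beta^2\wt(V_\alpha)$.

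\smallskip
\emph{Case 2: $t=0$, $u\ne0$.} Lemma \ref{l-Z} gives $\bar e(\alpha)\le\mw(V_\alpha)$. With the function $\rho$ used for surfaces, Proposition \ref{p-cut} applies with $K=\beta^2\sum_I\wt(V_\alpha)$. This gives \eqref{e-goal}.

\smallskip
\emph{Case 3: $t=u=0$ and $4\mid s$.} We pay for the loss in \eqref{e-odd} with the gain in \eqref{e-even}. To each odd $\alpha$ assign two even \emph{partners} $\alpha\pm\xi$, where
$$\xi=\begin{cases}(2,0)&\text{if }\alpha_2=0,\\ (0,2)&\text{if }\alpha_1=0\text{ and }|\alpha_2|>s,\\ (1,1)&\text{otherwise.}\end{cases}$$
The two partners lie in a common cell. In the first two cases this holds because $4\mid s$. In the third, $\xi$ is parallel to the walls $\alpha_1-\alpha_2=\pm s$, the number $\alpha_1+\alpha_2$ differs from $\pm s$ by at least $2$, and $\alpha$ is on no horizontal or vertical wall. Multiplying sections of equal degree over the two partners, we get
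\begin{equation}\label{e-ell}
2\ell(\alpha)\le\ell(\alpha+\xi)+\ell(\alpha-\xi).
\end{equation}
An even point is a partner of at most four odd points.

Suppose that $1+\rho\le\beta^3$. For even $\alpha$, let $b(\alpha)\le4\beta^3$ be the sum of $1+\rho$ over the odd points of $\Omega_2$ having $\alpha$ as a partner. In \eqref{e-win}, apply \eqref{e-odd} at the odd points, and \eqref{e-even} with $\theta=b(\alpha)/(1+\rho(\alpha))$ at the even points. By \eqref{e-ell}, the terms involving $\ell$ have sum at most zero. Hence
$$\int_{\Omega_0}f\le4\beta^2\sum_{\alpha\in\Lambda\cap\Omega_4}a(\alpha)\wt(V_\alpha),\qquad
a(\alpha)=\begin{cases}(1+\rho(\alpha))\bigl(1-\frac2{3v}\bigr)&\alpha\text{ odd},\\[2pt] 1+\rho(\alpha)+\frac{b(\alpha)}{3v}&\alpha\text{ even}.\end{cases}$$

Now we choose $\rho$. In the interior of the diamond we require $a(\alpha)=\beta^2$. This determines $\rho$ first at the odd interior points and then at the even ones, since an interior point is a partner only of interior points. The resulting values are symmetric under $\alpha\mapsto-\alpha$ and equal to $\epsilon+O(1/v)$. On the $4s$ boundary points let $\rho$ be the constant $\rho_0$ which makes the total mass $\frac13$. Then
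$$4s\rho_0=\tfrac13-\epsilon(s-1)^2+O(s^2/v).$$
Since $s^2/v=O(\epsilon/h^2)$, inequality \eqref{e-s} gives $0\le\rho_0\le\epsilon-2/v$. Thus $\rho$ satisfies the hypotheses of Lemma \ref{l-tri}, and $1+\rho\le\beta^3$.

We have $a=\beta^2$ in the interior of the diamond. On its boundary, where the weights are nonnegative, $a\le\beta^2$. Outside it, $a\le1+2/v$. So Proposition \ref{p-cut} again applies with $K=\beta^2\sum_I\wt(V_\alpha)$, and \eqref{e-goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Consider the family $X_{t,u}\times E^{n-4}$. A Segre product of Chow semistable cycles is Chow semistable. Indeed, by Zhang's description of the Chow norm \cite{Z}, a semistable cycle has a balanced cycle in its orbit closure and balanced cycles are semistable; and a Segre product of balanced cycles is balanced. Base points also persist in the product. So Theorem \ref{t-four} holds for this family too.

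Let $M$ be a component of the moduli space containing its smooth members. The maps of Theorem \ref{t-four} factor through $M$ on $tu\neq0$. An isomorphism of compactifications $\overline M_r\cong\overline M_{r'}$ would therefore identify the two maps. This is impossible when exactly one of them is regular at the origin.

For the normalizations, pass to a finite normal cover of the $(t,u)$-plane on which the moduli map lifts to the normalization of $M$. As normalization is finite, the lifted map extends to the normalization of $\overline M_r$ if and only if the original map extends to $\overline M_r$. The same contradiction follows.
\end{proof}

\end{document}
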